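\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cF}{{\mathcal F}}
\def\pa{\partial}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newenvironment{demo}{\noindent{\it Proof.--} }{\hfill$\square$\medskip}

\begin{document}

\title{A semi-classical inverse problem:\\
every potential on a generic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
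On a closed manifold of dimension $n\geq 3$ with a generic smooth metric, we
prove that the semi-classical spectrum of $\hbar^2\Delta+V$ determines $V$.
{\bf The smooth potential is arbitrary: it need not be symmetric, analytic or
generic.} Behind this result lies the fact that the squares of the Laplace
eigenfunctions span a dense subspace of $C^\infty$.

If the metric is generic of class $C^N$, $N>n/2$, one value of $\hbar$ is enough:
every $C^N$ potential is determined by its eigenvalues among all bounded
potentials. No assumption is made on the topology or on the geodesic flow.
\end{abstract}

\section{Introduction}

Our configuration space is a closed connected manifold $M$ of dimension
$n\geq 2$. It carries a Riemannian metric $g$, regarded as known, with Laplacian
$\Delta\geq 0$. A real potential $V$ defines the Hamiltonian $|\xi|_g^2+V(x)$ and
the Schr\"odinger operator
\[ \hat H=\hbar^2\Delta+V~, \]
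with eigenvalues $\lambda_0(\hbar)<\lambda_1(\hbar)\leq\cdots$. Two potentials $V$
and $V'$ have the {\it same semi-classical spectrum below $E$} if, for each
$E'<E$, we have $\lambda_j(\hbar)-\lambda'_j(\hbar)=O(\hbar^\infty)$ uniformly over
the $j$'s for which one of the two eigenvalues is at most $E'$. They are {\it
isospectral} if $\Delta+V$ and $\Delta+V'$ have the same eigenvalues with the same
multiplicities. We study the following question:

\medskip
{\bf does the spectrum determine $V$ when nothing is assumed about $V$?}
\medskip

For some metrics the answer is no (Section \ref{sec:counter}). We will see that
these metrics are exceptional. A property of metrics is called {\it generic} if it
holds on a countable intersection of dense open sets, in the $C^\infty$ or the
$C^N$ topology as specified.

\begin{theo}\label{theo:sc}
Let $n\geq 3$. The following holds for a generic smooth metric on $M$. If two
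smooth potentials $V$ and $V'$ have the same semi-classical spectrum below some
energy $E>\max V$, then $V=V'$.
\end{theo}

On the line, Colin de Verdi\`ere and Guillemin \cite{CVG} recover the Taylor series
of $V$ at a non degenerate critical point where $V'''\ne 0$, and Colin de
Verdi\`ere \cite{CV} recovers $V$ itself under genericity conditions. It is asked in
\cite{CVG} what remains true if $V'''=0$ or in higher dimension. The results for
wells in $\R^n$ obtained in \cite{GU,Hez,Wang,Wei} require reflection symmetries of
the potential, and the result of \cite{DHV} requires radial symmetry. In Theorem
\ref{theo:sc} all the hypotheses are carried by the known part of the operator.

The dependence on $\hbar$ can also be dispensed with. By a {\it Gevrey} function we
mean a function in one of the Gevrey classes of a fixed real analytic structure on
$M$. Analytic functions are included.

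\begin{theo}\label{theo:one}
Let $n\geq 3$.
\begin{enumerate}
\item Let $N>n/2$ be an integer. For a generic metric of class $C^N$, {\bf every}
potential $V$ in the Sobolev space $H^N(M)$ is determined by one spectrum: if
$V'\in L^\infty(M)$ is isospectral to $V$, then $V'=V$.
\item For a generic smooth metric, the same holds for every Gevrey potential $V$.
\end{enumerate}
\end{theo}

The closest earlier result is the theorem of Guillemin and Kazhdan \cite{GK},
extended to all dimensions by Croke and Sharafutdinov \cite{CS}: on a negatively
curved manifold with simple length spectrum, isospectral smooth potentials are
equal. Its proof inverts the X-ray transform on closed geodesics. To our knowledge,
uniqueness for all potentials was known only for such hyperbolic flows, which do
not exist on spheres or tori. Theorem \ref{theo:one} applies to metrics arbitrarily
close to any given one. On flat tori, partial results were obtained in \cite{ERT}.

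Let $\phi_j$ be a real orthonormal basis of eigenfunctions of $\Delta$. To first
order, a potential $f$ moves the eigenvalues by the numbers $\int f\phi_j^2$. The
linearized inverse problem therefore asks whether the $\phi_j^2$ form a complete
system. For a Sturm--Liouville operator they do not, and Borg \cite{Borg} needed two
spectra. Let us write $u_k(x)$ for the coefficients of the heat kernel of $\Delta$
on the diagonal.

\begin{theo}\label{theo:squares}
Let $n\geq 3$. For a generic smooth metric, the functions $u_k$ span a dense
subspace of $C^\infty(M)$, and so do the squares $\phi_j^2$.
\end{theo}

This should be compared with the generic linear independence of the squares, proved
for domains by Privat and Sigalotti \cite{PS}, and with the theorem of Wyman and Xi
\cite{WX} that they generically separate points. By Theorem \ref{theo:squares} they
separate distributions. One consequence needs no regularity of the potential:

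\begin{coro}\label{coro:bounded}
Let $n\geq 3$. For a generic smooth metric, the spectra of $\hbar^2\Delta+V$ for any
infinite set of values of $\hbar$ determine $V$ in $L^\infty(M)$.
\end{coro}

Whether most metrics are infinitesimally spectrally rigid is a question recorded in
\cite{Sch}; see also \cite[\S 1.1]{Zel}. We can settle its conformal part:

\begin{coro}\label{coro:conf}
Let $n\geq 3$ and let $g$ be a generic smooth metric. If $f\in C^\infty(M)$ and all
the eigenvalue branches of the metrics $e^{2sf}g$ have zero derivative at $s=0$, then
$f=0$.
\end{coro}

When both potentials are more regular, we can include surfaces, and we can work near
the bottom of a well (Section \ref{sec:wells}):

\begin{theo}\label{theo:wells}
Let $n\geq 2$.
\begin{enumerate}
\item Let $N>n/2$ be an integer. For a generic metric of class $C^N$, two isospectral
potentials in $H^{N+1}(M)$ are equal.
\item For a generic smooth metric and every $E$, two Gevrey potentials with the same
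semi-classical spectrum below $E$ satisfy $\min(V,E)=\min(V',E)$. If they are
analytic and $E>\min V$, they are equal.
\end{enumerate}
\end{theo}

In the second statement the minimum may be degenerate or resonant, and the cubic
terms may vanish.

All the proofs rest on one construction. A small corrugation of the metric adds to
$u_k$ a large oscillating term, linear in the corrugation, and a smaller quadratic
term whose mean is not zero. If $n\geq 3$, some corrugations do not change the scalar
curvature to first order. For these we can remove the oscillations to any order, and
$u_k$ becomes a large multiple of a prescribed square. The mechanism is borrowed from
the theory of high frequency gravitational waves \cite{CB,Bur}, and it is related to
the flexibility of scalar curvature found by Lohkamp \cite{Loh}. The positivity of the
leading term of a heat invariant, used for Theorem \ref{theo:one}, is the usual tool
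in compactness theorems for isospectral potentials \cite{Bru}.

The genericity is that of Baire, and the metrics we produce are not analytic. The
flat metric of \cite{CVG} is not covered.

\section{Counterexamples for special metrics}\label{sec:counter}

If $\sigma$ is an isometry of $g$, then $V$ and $V\circ\sigma$ have the same spectrum
for every $\hbar$, and $V-V\circ\sigma$ is orthogonal to all the $u_k$. On a
homogeneous manifold the $u_k$ are even constant. Every metric on the circle is
homogeneous, so our theorems have no analogue for $n=1$.

Isometries are not the only obstruction. Brooks \cite{Bro} used Sunada's method to
build isospectral potentials on negatively curved surfaces. On the line, the harmonic
oscillator has infinitely many isospectral deformations \cite{MT}, and there are
smooth wells, not related by a reflection or a translation, whose eigenvalues agree
modulo $O(\hbar^\infty)$ \cite{GH}.

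\section{Review of the heat invariants}

In this section $g$ is smooth. We write $\Rm$, $\Ric$ and $S$ for its Riemann, Ricci
and scalar curvatures. If $V$ is smooth, there is an expansion
\begin{equation}\label{equ:heat}
e^{-t(\Delta+V)}(x,x)\sim(4\pi t)^{-n/2}\sum_{k\geq0}t^ke_k(x)
\end{equation}
which holds in $C^\infty(M)$ and can be differentiated with respect to parameters
\cite{Gil}. Give the weight $j+2$ to $\nabla^j\Rm$ and to $\nabla^jV$. Then $e_k$ is a
universal polynomial of weight $2k$ in these tensors. We denote by $u_k=u_k(g)$ its
value for $V=0$, and we put $a_k(g,V)=\int e_k\,dv$.

A {\it scalar invariant of weight $2k$} is a linear combination of complete
contractions, of weight $2k$, of the tensors $\nabla^j\Rm$. By the Bianchi identities,
such an invariant can be written
\[ I=\ell(I)\,\Delta^{k-1}S+\text{terms of degree}\geq 2\text{ in the curvature}~, \]
where $\ell(I)$ is a constant.

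\subsection{Dependence on the potential}

For $V\in L^\infty$ and $0<t\leq1$, Duhamel's formula and H\"older's inequality for
traces give
\begin{equation}\label{equ:dyson}
Z(t,V):=(4\pi t)^{n/2}\Tr e^{-t(\Delta+V)}=\sum_{j\geq0}Z_j(t,V)~,\qquad
|Z_j(t,V)|\leq C\,\frac{(t\|V\|_\infty)^j}{j!}~.
\end{equation}
Here $Z_j$ is a homogeneous polynomial of degree $j$ in $V$, and
\begin{equation}\label{equ:Z1}
Z_1(t,V)=-t(4\pi t)^{n/2}\Tr\left(Ve^{-t\Delta}\right)\sim
-\sum_{k\geq0}t^{k+1}\int Vu_k\,dv~.
\end{equation}
For smooth $V$ we can therefore write
\begin{equation}\label{equ:split}
a_{k+1}(g,V)=a_{k+1}(g,0)-\int Vu_k\,dv+(-1)^{k+1}\cN_k(g,V)~,
\end{equation}
where $\cN_k$ collects the terms of degree at least $2$ in $V$.

We will use two published results. The first one is the formula of Branson, Gilkey
and \O rsted \cite{BGO}. For $m\geq3$,
\begin{equation}\label{equ:BGO}
\begin{split}
a_m(g,V)=(-1)^mc_m\int\Big(&(m^2-m-1)|\nabla^{m-2}S|^2+2|\nabla^{m-2}\Ric|^2\\
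&-4(2m+1)(m-1)\langle\nabla^{m-2}S,\nabla^{m-2}V\rangle\\
&+4(4m^2-1)|\nabla^{m-2}V|^2+\cdots\Big)\,dv~.
\end{split}
\end{equation}
Here $c_m^{-1}=2^{m+1}\cdot1\cdot3\cdots(2m+1)$, and the dots stand for monomials of
weight $2m$ with at least three factors. Comparing (\ref{equ:BGO}) for $m=k+1$ with
(\ref{equ:split}), we find
\begin{equation}\label{equ:ell}
\ell(u_k)=(-1)^{k-1}\,2k\,c_k\neq0~.
\end{equation}

The second one is due to Smith \cite{Smi}.

\begin{theo}[Smith]\label{theo:smith}
Let $V\in L^\infty(M)$ be real and let $N\geq0$ be an integer. Then $V\in H^N(M)$ if
and only if $Z(t,V)$ is equal to a polynomial in $t$ plus $O(t^{N+2})$ as $t\to0^+$.
\end{theo}

\subsection{The density of states}

Adding a constant to $V$ multiplies the heat kernel by an exponential. Hence
\[ \sum_kt^ke_k=e^{-tV}\sum_k\sum_{m=0}^{2k}t^{k+m}p_{k,m}~, \]
where $p_{k,m}$ has degree $m$ in the derivatives of $V$ of positive order, and contains
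$2k$ derivatives of $g$ and $V$ altogether. We have $p_{k,0}=u_k$. By
(\ref{equ:split}), we also have $\int p_{k,1}\,dv=0$.

The same polynomials give the semi-classical trace formula \cite{HR,BP,GW}. For $V$
smooth and $F\in C_0^\infty(\R)$,
\begin{equation}\label{equ:trace}
\Tr F(\hat H)\sim(2\pi\hbar)^{-n}\sum_{k\geq0}\hbar^{2k}D_k(F)~,\qquad
D_k(F)=\sum_{m=0}^{2k}\int F_{k+m}(V)\,p_{k,m}\,dv~,
\end{equation}
where
\[ F_j(y)=(-1)^j\int_{\R^n}F^{(j)}(y+|\xi|^2)\,d\xi~. \]
There are $O(\hbar^{-n})$ eigenvalues in a bounded interval. So the semi-classical
spectrum below $E$ determines the distributions $D_k$ on $]-\infty,E[$.

\section{Useful lemmas}

The term $\int Vu_k$ in (\ref{equ:split}) contains squares of $k$-th derivatives of the
metric. Our first lemma says that $k-1$ derivatives are enough to control the
nonlinear term.

\begin{lemm}\label{lemm:N}
Let $k\geq3$ with $k-1>n/2$. For each smooth $g$, the polynomial $\cN_k(g,\cdot)$
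extends continuously to $H^{k-1}(M)$. Given a smooth metric $g_0$ and $\rho>0$, there
is a constant $C$ such that
\[ -C\leq\cN_k(g,V)\leq C\left(1+\|V\|^2_{H^{k-1}}\right) \]
for all smooth $g$ in a $C^{k-1}$ neighbourhood of $g_0$ and all $V\in H^{k-1}$ with
$\|V\|_\infty\leq\rho$.
\end{lemm}

\begin{demo}
Take $V$ smooth. By (\ref{equ:BGO}), $\cN_k$ is a positive multiple of
$\int|\nabla^{k-1}V|^2dv$, plus integrals of monomials of weight $2k+2$. Each of these
monomials has at least three factors, of which at least two involve $V$. Write them in
a fixed finite atlas, using a partition of unity. A monomial then contains at most
$2k-2$ derivatives of $g$ and $V$, and at most $2k-4$ of them fall on $V$.

If one factor carries more than $k-1$ derivatives, we remove the excess by integrating
by parts. Afterwards no factor carries more than $k-1$ derivatives. The factors $V$
still carry at most $2k-4$ derivatives in all. Indeed, if the factor with an excess was
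a factor $V$, their number has not increased. If it was a factor $g$, it has kept $k-1$
derivatives, and at most $k-1\leq2k-4$ are left for the others.

The factors $g$ are now bounded on a $C^{k-1}$ neighbourhood of $g_0$. For
$|\alpha|\leq k-1$, the Gagliardo--Nirenberg inequality reads
\[ \|\pa^\alpha V\|_{L^{2(k-1)/|\alpha|}}\leq
C\,\|V\|_\infty^{1-\frac{|\alpha|}{k-1}}\,\|V\|_{H^{k-1}}^{\frac{|\alpha|}{k-1}}~. \]
With H\"older's inequality, it bounds each integral by
$C(1+\|V\|_{H^{k-1}})^{2-\frac{2}{k-1}}$. On the other hand
\[ C^{-1}\|V\|^2_{H^{k-1}}-C\leq\int|\nabla^{k-1}V|^2dv\leq C\|V\|^2_{H^{k-1}}~, \]
because $\nabla^{k-1}V$ involves only $k-2$ derivatives of $g$. This proves the two
bounds for smooth $V$. Since $H^{k-1}\subset L^\infty$, the same estimates give the
continuity of $\cN_k$, and the bounds extend by density.
\end{demo}

From now on, (\ref{equ:split}) defines $a_{k+1}(g,V)$ for $V\in H^{k-1}$.

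\begin{lemm}\label{lemm:inv}
Let $g$ be smooth and let $N>n/2$. If $V\in H^N$ and $V'\in L^\infty$ are isospectral,
then $V'\in H^N$ and $a_{N+2}(g,V')=a_{N+2}(g,V)$.
\end{lemm}

\begin{demo}
The first assertion follows from Theorem \ref{theo:smith}. For the second one, let
$\delta_t$ be the divided difference of order $N+2$ at the points $t,2t,\dots,(N+3)t$.
It is enough to prove that $\delta_tZ(\cdot,W)\to a_{N+2}(g,W)$ as $t\to0$, for every
$W\in H^N$.

By (\ref{equ:dyson}), the terms $Z_j$ with $j>N+2$ contribute $O(t)$. By Theorem
\ref{theo:smith}, the sum $\sum_{j\leq N+2}\theta^j\delta_tZ_j(\cdot,W)$ stays bounded
for each real $\theta$. Hence each $\delta_tZ_j(\cdot,W)$ stays bounded. These are
continuous homogeneous polynomials in $W\in H^N$. By polarization and the uniform
boundedness principle, they are equicontinuous on bounded sets. The convergence holds
for smooth $W$ by (\ref{equ:heat}), so it holds for all $W\in H^N$.
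\end{demo}

\begin{lemm}\label{lemm:closed}
If $g_i\to g$ uniformly and $V_i\to V$ weak-$*$ in $L^\infty$, then each eigenvalue of
$\Delta_{g_i}+V_i$ converges to the corresponding eigenvalue of $\Delta_g+V$.
\end{lemm}

\begin{demo}
The squares of the functions in the unit ball of $H^1$ form a relatively compact subset
of $L^1$. So the quadratic forms $\int(|du|^2_{g_i}+V_iu^2)dv_{g_i}$ and
$\int u^2dv_{g_i}$ converge uniformly on this ball, and the min-max principle applies.
\end{demo}

\section{Corrugated metrics: the first terms}\label{sec:first}

We fix a smooth metric $g_0$, an integer $k\geq3$, a number $\delta>0$, a chart $U$ with
first coordinate $\varphi$, and a real function $\beta\in C_0^\infty(U)$. A {\it profile}
is a smooth symmetric $2$-tensor $h(x,\theta)$ on $M$ which is $2\pi$-periodic with mean
zero in $\theta$, and which vanishes for $x\notin\supp\beta$. Given profiles
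$h_0,\dots,h_J$ and a large parameter $\mu$, we put
\begin{equation}\label{equ:gmu}
g_\mu=g_0+\mu^{1-k}\sum_{j=0}^J\mu^{-j}h_j\big(x,\mu\varphi(x)\big)~.
\end{equation}
The first profile will always be
\[ h_0=\delta\,\beta\,|d\varphi|^{-k}\,\Pi\cos\theta~, \]
where the {\it polarization} $\Pi$ is a symmetric $2$-tensor on $U$, and norms are taken
with respect to $g_0$. With a constant $C$ which does not depend on
$\delta,h_1,\dots,h_J$, we have
\begin{equation}\label{equ:small}
\limsup_{\mu\to\infty}\|g_\mu-g_0\|_{C^{k-1}}\leq C\delta~.
\end{equation}

Let $P(g)$ be given in the chart by a finite sum of terms
$b(x,g)\,\pa^{\alpha_1}g\cdots\pa^{\alpha_r}g$, with $b$ smooth and
$\sum|\alpha_i|\leq d\leq2k$. A bar will denote the mean in $\theta$.

\begin{lemm}\label{lemm:exp}
There are smooth functions $P_j(x,\theta)$, periodic in $\theta$ and independent of
$\theta$ for $x\notin\supp\beta$, such that for all $L$ and $s$
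\[ P(g_\mu)=\sum_{j=0}^{L}\mu^{k+1-j}P_j(x,\mu\varphi)+O(\mu^{k-L+s})
\quad\text{in }C^s_{\rm loc}(U)~. \]
They have the following properties.
\begin{enumerate}
\item $\bar P_j=0$ for $j<k-1$.
\item $\bar P_{k-1}$ is the mean of the terms which are quadratic in $h_0$ and in which
$2k$ derivatives fall on the variable $\theta$. It vanishes if $d<2k$.
\item The profile $h_j$ does not occur in $P_0,\dots,P_{j-1}$. It occurs in $P_j$ only
through the terms which are linear in $h_j$ and in which $2k$ derivatives fall on
$\theta$.
\end{enumerate}
\end{lemm}

\begin{demo}
We Taylor expand in $g_\mu-g_0$. On a profile, $\pa$ acts as
$\pa_x+\mu\,d\varphi\,\pa_\theta$. A term which contains $l\geq1$ profiles
$h_{j_1},\dots,h_{j_l}$, with $i\leq d$ derivatives on $\theta$, carries the factor
\[ \mu^{\,i-l(k-1)-j_1-\cdots-j_l}~. \]
The exponent is at most $k+1$ for $l=1$, at most $2$ for $l=2$, and at most $3-k\leq0$
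for $l\geq3$. The term with $l=0$ is $P(g_0)$. The terms with $l=1$ have mean zero, since
this is true of the profiles and of their derivatives. All the assertions follow.
\end{demo}

Assume now that $n\geq3$. Choose an orthonormal coframe $e^1,\dots,e^n$ of $g_0$ on $U$,
with $e^1=d\varphi/|d\varphi|$, and take
\begin{equation}\label{equ:TT}
\Pi=e^2\otimes e^2-e^3\otimes e^3~.
\end{equation}
Let $P=I$ be a scalar invariant of weight $2k$.

\medskip\noindent{\it The linear term.} The principal symbol of the linearized scalar
curvature is $h\mapsto|\xi|^2\operatorname{tr}h-h(\xi,\xi)$. For $\xi=d\varphi$, it
vanishes on $\Pi$, and it sends $g_0$ to $(n-1)|d\varphi|^2$. Only the term
$\ell(I)\Delta^{k-1}S$ contributes to the part of order $2k$ of the linearization of $I$.
Hence $P_0=0$. Moreover, if $h_j=w_jg_0$ with $w_j$ a scalar function and $j\geq1$, then
\begin{equation}\label{equ:homol}
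P_j=(-1)^k(n-1)\,\ell(I)\,|d\varphi|^{2k}\,\pa_\theta^{2k}w_j+R_j~,
\end{equation}
where $R_j$ depends only on $h_0,\dots,h_{j-1}$.

\medskip\noindent{\it The quadratic term.} The terms in part 2 of Lemma \ref{lemm:exp}
contain no derivative with respect to $x$, so they can be computed with frozen
coefficients. On the torus $(\R/2\pi{\mathbb Z})^n$, consider the metrics
\[ g^\varepsilon=dx_1^2+\cdots+dx_n^2+\varepsilon\cos x_1\,(dx_2^2-dx_3^2)~. \]
By the previous paragraph, $I(g^\varepsilon)=O(\varepsilon^2)$. Define $q(I)$ by
\[ (2\pi)^{-n}\int I(g^\varepsilon)\,dv=q(I)\,\varepsilon^2+O(\varepsilon^3)~. \]
The factor $|d\varphi|^{-k}$ in $h_0$ compensates for the $2k$ derivatives, and we obtain
\begin{equation}\label{equ:mean}
\bar P_{k-1}=q(I)\,\delta^2\beta^2~.
\end{equation}
For $g^\varepsilon$ we have $S=O(\varepsilon^2)$ and
$\Ric=\frac{\varepsilon}{2}\cos x_1\,(dx_2^2-dx_3^2)+O(\varepsilon^2)$. The mean of
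$|\nabla^{k-2}\Ric|^2$ is therefore $\varepsilon^2/4+O(\varepsilon^3)$, and
(\ref{equ:BGO}) gives
\begin{equation}\label{equ:q}
q(u_k)=(-1)^k\,\frac{c_k}{2}\neq0~.
\end{equation}

\section{The induction}

\begin{prop}\label{prop:key}
Let $n\geq3$, let $I$ be a scalar invariant of weight $2k$ with $\ell(I)\neq0$, and let
$s\geq0$ be an integer. With the polarization (\ref{equ:TT}), one can choose
$h_1,\dots,h_J$ so that
\[ I(g_\mu)=q(I)\,\delta^2\mu^2\beta^2+O(\mu)\quad\text{in }C^s(M)~. \]
\end{prop}

\begin{demo}
We take $J=k+s$ and $h_j=w_jg_0$ for $1\leq j\leq J$. Assume that $w_1,\dots,w_{j-1}$
have been chosen so that $P_0,\dots,P_{j-1}$ do not depend on $\theta$. This holds for
$j=1$, since $P_0=0$.

The operator $\pa_\theta^{2k}$ is invertible on periodic functions of mean zero. So there
is a unique $w_j$ of mean zero such that
\[ (-1)^k(n-1)\,\ell(I)\,|d\varphi|^{2k}\,\pa_\theta^{2k}w_j=\bar R_j-R_j~. \]
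It is smooth, and it vanishes for $x\notin\supp\beta$ because $R_j=\bar R_j$ there. By
(\ref{equ:homol}), $P_j$ does not depend on $\theta$. By part 3 of Lemma \ref{lemm:exp},
the earlier coefficients are unchanged.

After $J$ steps, we have $P_j=\bar P_j$ for all $j\leq J$. The terms with $j<k-1$ vanish
by part 1 of Lemma \ref{lemm:exp}. The term $j=k-1$ is given by (\ref{equ:mean}). The
terms with $k\leq j\leq J$ do not oscillate, so they are $O(\mu)$ in $C^s$. The remainder
is $O(\mu^{k-J+s})=O(1)$ in $C^s$. Outside $\supp\beta$, we have $I(g_\mu)=I(g_0)$.
\end{demo}

\section{The squares of the eigenfunctions}\label{sec:squares}

We fix a finite atlas $(U_i)$ and a countable set $\cB$ of real functions. Each of them
is compactly supported in some $U_i$, and $\cB$ contains a dense subset of each
$C_0^\infty(U_i)$.

The functions $\beta^2$, $\beta\in\cB$, span a dense subspace of $C^\infty(M)$. Indeed,
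if $\psi,\chi\in C_0^\infty(U_i)$ and $\chi=1$ on $\supp\psi$, then
$4\psi=(\chi+\psi)^2-(\chi-\psi)^2$.

\begin{prop}\label{prop:dense}
Let $n\geq3$. For each large $k$, let $I_k$ be a scalar invariant of weight $2k$ with
$\ell(I_k)\neq0$ and $q(I_k)\neq0$. For a generic smooth metric $g$, each $\beta^2$ with
$\beta\in\cB$ is a limit in $C^\infty(M)$ of multiples of the functions $I_k(g)$. In
particular, the $I_k(g)$ span a dense subspace.
\end{prop}

\begin{demo}
Given $\beta\in\cB$ and an integer $s\geq1$, consider the set of metrics $g$ such that
\[ \|\tau I_k(g)-\beta^2\|_{C^s}<1/s\quad\text{for some }k\text{ and some }\tau\in\R~. \]
This set is open. Let us show that it is dense. A neighbourhood of a smooth metric $g_0$
contains all the smooth metrics of some $C^{k-1}$ ball centred at $g_0$, and $k$ can be
taken as large as we wish. By (\ref{equ:small}), if $\delta$ is small, this ball contains
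the metrics $g_\mu$ of Proposition \ref{prop:key} for all large $\mu$. They belong to our
set for large $\mu$, with $\tau^{-1}=q(I_k)\delta^2\mu^2$. It remains to intersect over
$\beta$ and $s$.
\end{demo}

\noindent{\it Proof of Theorem \ref{theo:squares}.--}
By (\ref{equ:ell}) and (\ref{equ:q}), Proposition \ref{prop:dense} applies to $I_k=u_k$.
Let $f$ be a distribution which vanishes on all the $\phi_j^2$. The heat kernel on the
diagonal is a series in the $\phi_j^2$ which converges in $C^\infty(M)$, so $f$ vanishes
on it for every $t>0$. By (\ref{equ:heat}), $f$ vanishes on all the $u_k$, hence $f=0$.
The Hahn--Banach theorem gives the conclusion.
\hfill$\square$\medskip

\noindent{\it Proof of Corollary \ref{coro:bounded}.--}
Assume that $\theta V$ and $\theta V'$ are isospectral for infinitely many values of
$\theta=\hbar^{-2}$. Take $m$ of these values. For each of them, (\ref{equ:dyson}) gives
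\[ \sum_{j=1}^m\theta^j\big(Z_j(t,V)-Z_j(t,V')\big)=O(t^{m+1})~. \]
The Vandermonde matrix is invertible, so $Z_1(t,V)-Z_1(t,V')=O(t^{m+1})$, and $m$ is
arbitrary. By (\ref{equ:Z1}), $V-V'$ is orthogonal to all the $u_k$. It vanishes by
Theorem \ref{theo:squares}.
\hfill$\square$\medskip

\noindent{\it Proof of Corollary \ref{coro:conf}.--}
After integrating by parts, we can write
\[ \frac{d}{ds}\Big|_{s=0}a_k(e^{2sf}g,0)=\int fI_k(g)\,dv~, \]
where $I_k$ is a scalar invariant of weight $2k$. Taking $f=1$, we get
$\int I_k\,dv=(n-2k)\,a_k(g,0)$. Hence $q(I_k)=(n-2k)\,q(u_k)$, which is not zero for
large $k$.

If $g$ is a flat metric on a torus, the second derivative of $a_k(e^{2sf}g,0)$ at $s=0$ is
$2(n-1)\,\ell(I_k)\int f\Delta^kf\,dv$. By (\ref{equ:BGO}), it is not zero for non constant
$f$. So $\ell(I_k)\neq0$, and Proposition \ref{prop:dense} applies.

If all the eigenvalues are stationary at $s=0$, so is the heat trace, and so are the $a_k$.
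Then $f$ is orthogonal to all the $I_k(g)$, and $f=0$.
\hfill$\square$

\section{Getting the potential from the density of states}

We prove Theorem \ref{theo:sc} for any metric whose coefficients $u_k$ span a dense
subspace. Let $D_k$ and $D'_k$ be the distributions (\ref{equ:trace}) attached to $V$ and
$V'$. They agree on $]-\infty,E[$.

The distribution $D_0$ is a constant multiple of the function
$\lambda\mapsto\int(\lambda-V)_+^{n/2-1}dv$. By Abel inversion, it determines the volume of
$\{V<\lambda\}$ for $\lambda<E$. Since $E>\max V$, it follows that $\max V'=\max V$.

More generally, $D_k$ is a constant multiple of
\[ \sum_{m=0}^{2k}\left(\frac{d}{d\lambda}\right)^{k+m}
\int(\lambda-V)_+^{n/2-1}\,p_{k,m}\,dv~. \]
This distribution is tempered, it vanishes for $\lambda<\min V$, and it is real analytic for
$\lambda>\max V$. By analytic continuation, $D_k=D'_k$ on the whole line. We can then evaluate
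both sides on $F(\lambda)=e^{-t\lambda}$, for which $F_j(y)=\pi^{n/2}t^{j-n/2}e^{-ty}$. We find
that the entire function
\[ t\mapsto\int e^{-tV}\sum_{m=0}^{2k}t^mp_{k,m}\,dv \]
is the same for $V$ and for $V'$. As $p_{k,0}=u_k$ and $\int p_{k,1}\,dv=0$, its derivative at
$t=0$ is $-\int Vu_k\,dv$. So $V-V'$ is orthogonal to all the $u_k$, and $V=V'$.
\hfill$\square$

\begin{rem}{\bf The last step of the reconstruction is linear.}
Let $g$ be generic and let $x\in M$. Apply Proposition \ref{prop:dense} to functions $\beta$
which concentrate at $x$. We obtain a sequence $k_i$, depending only on $g$ and $x$, such that
for every smooth $V$
\[ V(x)=\lim_{i\to\infty}\frac{\int Vu_{k_i}\,dv}{\int u_{k_i}\,dv}~. \]
\end{rem}

\section{Getting the potential from one spectrum}\label{sec:one}

With one value of $\hbar$, the linear and nonlinear terms of (\ref{equ:split}) can no longer be
separated. We will make the linear term dominate, and we will use the sign of the nonlinear term
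to deal with a competitor $V'$ whose derivatives are not under control.

The two parts of Theorem \ref{theo:one} are proved together. In part 1, $\cM$ is the space of
$C^N$ metrics and $\cK$ is a closed ball of $H^N(M)$. In part 2, $\cM$ is the space of smooth
metrics and $\cK$ is a compact subset of $C^\infty(M)$. In both cases, countably many sets $\cK$
cover the potentials $V$ of the statement.

For $\beta\in\cB$ and an integer $\rho\geq1$, let $\cF=\cF(\cK,\beta,\rho)$ be the set of
metrics $g\in\cM$ which admit an isospectral pair $(V,V')$ with
\begin{equation}\label{equ:bad}
V\in\cK~,\qquad\|V'\|_\infty\leq\rho~,\qquad\int(V'-V)\,\beta^2\,dv_g\geq\frac1\rho~.
\end{equation}

\begin{lemm}\label{lemm:F}
The set $\cF$ is closed and has empty interior.
\end{lemm}

\begin{demo}
The potentials in (\ref{equ:bad}) range over weak-$*$ compact subsets of $L^\infty$, so $\cF$ is
closed by Lemma \ref{lemm:closed}.

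Assume that its interior is not empty. Smooth metrics are dense in $\cM$. So $\cF$ contains all
the smooth metrics of a $C^{k-1}$ ball centred at a smooth metric $g_0$. Here $k=N+1$ in part 1,
and $k$ is a large integer in part 2. In both cases $k\geq3$, $k-1>n/2$, and $\cK$ is bounded in
$H^{k-1}$. We shrink the ball so that Lemma \ref{lemm:N} applies.

Let $g_\mu$ be the metrics given by Proposition \ref{prop:key} for $I=u_k$ and $s=0$, with
$\delta$ so small that they lie in the ball for large $\mu$. Each of them has an isospectral pair
$(V_\mu,V'_\mu)$ which satisfies (\ref{equ:bad}). By Lemma \ref{lemm:inv}, $V'_\mu\in H^{k-1}$,
and the two potentials have the same invariant $a_{k+1}$. By (\ref{equ:split}), this means that
\begin{equation}\label{equ:balance}
(-1)^k\int(V'_\mu-V_\mu)\,u_k(g_\mu)\,dv_{g_\mu}=\cN_k(g_\mu,V_\mu)-\cN_k(g_\mu,V'_\mu)~.
\end{equation}
Apply the upper bound of Lemma \ref{lemm:N} to $V_\mu$ and the lower bound to $V'_\mu$. We see
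that the right hand side is bounded above, uniformly in $\mu$. On the other hand, $V'_\mu-V_\mu$
is bounded in $L^\infty$. By Proposition \ref{prop:key}, (\ref{equ:q}) and (\ref{equ:bad}), the
left hand side is at least
\[ \frac{c_k\,\delta^2}{2\rho}\,\mu^2-O(\mu)~. \]
This is a contradiction for large $\mu$.
\end{demo}

\noindent{\it End of the proof of Theorem \ref{theo:one}.--}
A generic $g\in\cM$ belongs to none of the countably many sets $\cF$. Let $(V,V')$ be an
isospectral pair for such a metric, as in the statement. Then $\int(V'-V)\beta^2dv\leq0$ for
every $\beta\in\cB$, hence $V'\leq V$ almost everywhere.

The normalized ground state $\psi$ of $\Delta+V$ is positive. Using it as a test function for
$\Delta+V'$, we get
\[ \lambda'_0\leq\lambda_0+\int(V'-V)\,\psi^2\,dv~. \]
Since $\lambda'_0=\lambda_0$, we must have $V'=V$.
\hfill$\square$

\section{The case of surfaces and of potential wells}\label{sec:wells}

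In dimension 2 the polarization (\ref{equ:TT}) does not exist. But the oscillating terms are
harmless if we only integrate them against functions which are smooth enough. In this section
$n\geq2$, and $g_\mu$ is given by (\ref{equ:gmu}) with $J=0$ and $\Pi=g_0$.

\begin{lemm}\label{lemm:soft}
There is a constant $\gamma_k\neq0$ such that, uniformly for $f$ in a bounded subset of $H^k(M)$,
\[ \int f\,u_k(g_\mu)\,dv_{g_\mu}=\gamma_k\,\delta^2\mu^2\int f\beta^2\,dv_{g_0}+O(\mu)~. \]
If $P$ is as in Lemma \ref{lemm:exp} with $d<2k$, and if $f$ is supported in a fixed compact
subset of $U$, then $\int fP(g_\mu)\,dx=O(\mu)$ with the same uniformity.
\end{lemm}

\begin{demo}
We use Lemma \ref{lemm:exp} with $L=k-1$, so that the remainder is $O(\mu)$. The function
$P_j-\bar P_j$ is the $k$-th derivative in $\theta$ of a periodic function supported over
$\supp\beta$. Integrating by parts $k$ times in the variable $\varphi$, we get
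\[ \int f\,(P_j-\bar P_j)(x,\mu\varphi)\,dx=O\left(\mu^{-k}\|f\|_{H^k}\right)~. \]
Therefore $\int fP(g_\mu)\,dx=\mu^2\int f\bar P_{k-1}\,dx+O(\mu)$. This proves the second
assertion.

For the first one, take $P(g)=u_k(g)\,dv_g/dv_{g_0}$. Freezing the coefficients as in Section
\ref{sec:first}, we find $\bar P_{k-1}=\gamma_k\delta^2\beta^2$. Here $(2\pi)^n\gamma_k$ is the
coefficient of $\varepsilon^2$ in $a_k$ for the metric $(1+\varepsilon\cos x_1)\sum dx_i^2$ on the
torus. This metric has $S=(n-1)\,\varepsilon\cos x_1+O(\varepsilon^2)$, so $\gamma_k\neq0$ by
(\ref{equ:BGO}).
\end{demo}

\subsection{Proof of part 1 of Theorem \ref{theo:wells}}

We follow Section \ref{sec:one}, with $k=N+1$. We replace (\ref{equ:bad}) by the conditions
\[ \|V\|_{H^k}\leq\rho~,\qquad\|V'\|_{H^k}\leq\rho~,\qquad
\Big|\int(V'-V)\,\beta^2\,dv_g\Big|\geq\frac1\rho~. \]
The corresponding set of $C^N$ metrics is closed. If it had an interior point, it would contain a
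family $g_\mu$ for large $\mu$. The right hand side of (\ref{equ:balance}) would then be bounded,
by Lemma \ref{lemm:N}, and the left hand side would be unbounded, by Lemma \ref{lemm:soft}. So
these sets are nowhere dense. Outside their union, isospectral potentials satisfy
$\int(V'-V)\beta^2dv=0$ for all $\beta\in\cB$, and they are equal.
\hfill$\square$

\subsection{Proof of part 2 of Theorem \ref{theo:wells}}

It is enough to consider rational values of $E$. Let $\cK$ be a compact subset of $C^\infty(M)$,
let $\beta\in\cB$, let $\rho\geq1$ be an integer, and let $\chi$ belong to a countable dense subset
of $C_0^\infty(]-\infty,E[)$. Consider the set of smooth metrics $g$ for which there exist
$V,V'\in\cK$ such that $D_k=D'_k$ on $]-\infty,E[$ for all $k$, and
\[ \Big|\int\big(\chi(V)-\chi(V')\big)\beta^2\,dv_g\Big|\geq\frac1\rho~. \]
This set is closed, because $D_k(F)$ depends continuously on $g$ and $V$. If it had an interior
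point, then for some large $k$ it would contain a family $g_\mu$ for large $\mu$. Let
$(V_\mu,V'_\mu)$ be the corresponding pairs.

The map $F\mapsto F_k$ is the composition of a derivative and an Abel transform. It is invertible
on the smooth functions which vanish on a given half-line $[E',+\infty[$. Moreover, $F_k(y)$ depends
only on the values of $F$ on $[y,+\infty[$. So there is $F\in C_0^\infty(]-\infty,E[)$ such that
$F_k(V)=\chi(V)$ for all $V\in\cK$.

In (\ref{equ:trace}), the term $m=0$ of $D_k(F)$ is then $\int\chi(V)u_k\,dv$. In the terms with
$m\geq1$, fewer than $2k$ derivatives fall on $g$, and the factors which involve $V$ range over a
bounded subset of $H^k$. Lemma \ref{lemm:soft} gives
\[ 0=D_k(F)-D'_k(F)=\gamma_k\,\delta^2\mu^2\int\big(\chi(V_\mu)-\chi(V'_\mu)\big)\beta^2\,dv_{g_0}
+O(\mu)~, \]
which is impossible for large $\mu$.

Countably many sets $\cK$ cover the Gevrey functions. Hence, for a generic metric, two Gevrey
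potentials with the same semi-classical spectrum below $E$ satisfy $\chi(V)=\chi(V')$ for all
$\chi\in C_0^\infty(]-\infty,E[)$. This means that $\min(V,E)=\min(V',E)$. If $E>\min V$, the
potentials agree on a non empty open set, and if they are analytic they agree everywhere.
\hfill$\square$

\section{Open problems}

\begin{itemize}
\item {\bf For a generic smooth metric, does one spectrum determine every smooth potential?}
The proof of part 2 of Theorem \ref{theo:one} works for any countable union of compact subsets of
$C^\infty(M)$. But $C^\infty(M)$ is not such a union. In (\ref{equ:balance}), a potential which is
rougher than the metric at every scale can hide the linear term.

\item {\bf Are the squares of the eigenfunctions complete on a generic surface?}
A positive answer for the coefficients $u_k$ would extend Theorem \ref{theo:sc} to $n=2$. Our
construction uses the conformal factor to remove the oscillations, and on a surface no other
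polarization is left to carry the function $\beta$.

\item {\bf Does Corollary \ref{coro:conf} hold for all deformations of the metric, modulo
diffeomorphisms?}
One would have to remove the oscillations of a tensor instead of a scalar, and the same difficulty
appears.

\item {\bf Which analytic metrics have the properties proved here?}
Corrugations of amplitude $\mu^{1-k}$ are not small in any analytic norm, so this question requires
a different method.
\end{itemize}

\end{document}
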